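\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{defin}{Definition}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}

\title[Topologically mixing right triangles]{Topological mixing for billiards in almost every right triangle and parallelogram}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that the billiard flow is topologically mixing on its three dimensional phase space in all but countably many right triangles, in all but countably many isosceles triangles, and in almost every parallelogram. The hypothesis is explicit. It holds for the $3$-$4$-$5$ triangle, and for two elastic point masses on a segment with any rational mass ratio other than $1$, $3$ and $1/3$.
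\end{abstract}
\maketitle

\section{Introduction}
In almost every right triangle, each open set of billiard trajectories reaches each other one at all sufficiently large times. We prove this under an arithmetic condition that can be checked on a given table.

\begin{defin}
The billiard flow in a polygon $Q$ is \emph{topologically mixing} if for all nonempty open sets $U,V\subset \operatorname{int}(Q)\times S^1$ there is $T$ with the following property. For every $t\geq T$, some billiard trajectory of length $t$ starts in $U$, ends in $V$ and meets no vertex.
\end{defin}

An angle is \emph{irrational} if it is not in $\pi\Q$. If all angles of $Q$ are rational, the flow has a nonconstant continuous integral and is not even transitive. Our main result is a converse for right triangles, up to a thin set of algebraic parameters.

\begin{thm}\label{right}
Consider a right triangle with irrational acute angles, legs $a,b$ and hypotenuse $c$. If $c/2a$ and $c/2b$ are not both algebraic integers, then its billiard flow is topologically mixing.
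\end{thm}

Two elastic point masses on a segment, at fixed energy, are equivalent to the billiard in a right triangle with $(b/a)^2$ equal to the ratio of the masses \cite{MT}.

\begin{cor}\label{masses}
The flow of two elastic point masses on a segment is topologically mixing if the mass ratio is transcendental, or is rational and different from $1$, $3$ and $1/3$. In particular the billiard flow is topologically mixing in all but countably many right triangles, and in every right triangle with unequal integer legs.
\end{cor}

\begin{rem}
For a residual set of polygons the billiard flow is transitive \cite{ZK}, ergodic \cite{KMS} and weakly mixing \cite{CFo}, and the billiard map is topologically weakly mixing \cite{BT}. Vorobets \cite{V} gave explicit ergodic polygons with very well approximable angles. Two recent preprints \cite{O} prove ergodicity and weak mixing for every triangle with an irrational angle. We do not use them. Weak mixing joins $U$ to $V$ for a set of times of density one, and gives no information about the remaining times. Chaika and Fickenscher \cite{CFi} obtained topological mixing for some L-shaped tables, but only in a fixed direction, on a two dimensional invariant surface. Whether any polygon is topologically mixing on the full phase space is asked in \cite[Section 1.2]{CFo} and at the end of \cite{BT}, and we know of no example in the literature. For right triangles, numerical work has suggested weak mixing \cite{ACG} and even nonergodicity \cite{WCP}.
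\end{rem}

A rhombus is tiled, by reflections, by four right triangles or by two isosceles triangles. So it is enough to treat parallelograms.

\begin{thm}\label{para}
Let $P$ be a parallelogram with sides $a,b$ and an irrational angle $\beta$. Its billiard flow is topologically mixing in each of the following cases:
\begin{enumerate}
\item $\cos\beta$ is transcendental over $\Q(b/a)$;
\item $a=b$, and $\dfrac1{2\sin(\beta/2)}$ and $\dfrac1{2\cos(\beta/2)}$ are not both algebraic integers.
\end{enumerate}
In case (2) the same holds for the isosceles triangle with apex angle $\beta$.
\end{thm}

The arithmetic serves only to verify a geometric condition on the unfolding of $P$, which is described in Section \ref{prelim}.

\begin{defin}
A \emph{gate} is a saddle connection of the unfolding which joins an acute vertex to an obtuse vertex. A direction is \emph{perpendicular} if it is orthogonal to a side of $P$ or, when $P$ is a rhombus, to a diagonal.
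\end{defin}

\begin{thm}\label{criterion}
Let $P$ be a parallelogram with an irrational angle. If some perpendicular direction is parallel to no gate, then the billiard flow in $P$ is topologically mixing.
\end{thm}

\subsection{Outline of the argument}
The idea comes from \cite{CFi}. There an orbit repeats one block many times, crosses a connecting word, and then repeats a second block. The numbers of repetitions can be changed freely, and since the two block lengths are coprime, all lengths in a long interval occur. The blocks are produced by a Baire category argument.

Here the table is fixed, and the blocks are two parallel cylinders of periodic orbits. A trajectory almost parallel to them winds many times around the first, crosses some intermediate cylinders, and enters the second. Three facts are needed.
\begin{itemize}
\item Every trajectory that visits many copies of $P$ in the unfolding meets a given open set.
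\item A perpendicular direction without gates contains an infinite chain of adjacent cylinders which visit more and more copies of $P$.
\item The visit times to an open set can be made nearly dense modulo any given $L>0$. This takes the place of coprimality.
\end{itemize}
All three come from the central symmetry of $P$, which makes the unfolding a double cover of a planar strip.

The second fact builds on the work of Cipra, Hanson and Kolan \cite{CHK} and of Troubetzkoy \cite{T1,T2} on perpendicular periodic orbits and escape orbits in right triangles. We prove the version we need, because a gate can block escape. The separation properties in Section \ref{involution} are known for compact hyperelliptic surfaces \cite{L,DU}.

\subsection{Structure of the paper}
Section \ref{prelim} describes the unfolding and recalls standard facts. Section \ref{setup} establishes the first two facts above. Section \ref{mixing} establishes the third and proves Theorem \ref{criterion}. Section \ref{arith} deduces the other results.

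\section{Preliminaries}\label{prelim}
Throughout, $P$ is a parallelogram with sides $a,b$ and an irrational angle $\beta\in(0,\pi)$.

\subsection{The unfolding}
Put $e_k=ae^{ik\beta}$ for even $k$ and $e_k=be^{ik\beta}$ for odd $k$. Let $P_k$ be the parallelogram spanned by $e_k$ and $e_{k+1}$. Reflection in $\R e_{k+1}$ takes $P_k$ to $P_{k+1}$. Glue each side of $P_k$ parallel to $e_{k+1}$ to its mirror image, by a translation, and remove the corners. The result is a translation surface $S$. Straight lines in $S$ fold to billiard trajectories in $P=P_0$. We write $E_k$ for the union of the two sides shared by $P_{k-1}$ and $P_k$.

The corners form four \emph{vertices}, each of infinite angle. The corners $0$ form a vertex $A$, the corners $e_k+e_{k+1}$ form a vertex $A'$, and the others form two vertices $B,B'$. We speak of vertices of \emph{type $A$} and \emph{type $B$}. Replacing $\beta$ by $\pi-\beta$ exchanges the types. A gate is a saddle connection whose ends have different types. For example, every side is a gate.

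Rotation by $2\beta$ induces an isometry $\rho$ of $S$ which takes $P_k$ to $P_{k+2}$ and preserves the folding. We regard an open subset $U$ of the phase space as a $\rho$-invariant open set of unit tangent vectors of $S$. A \emph{segment} is straight and oriented, and has no vertex in its interior. It \emph{meets} $U$ if one of its tangent vectors is in $U$. Its \emph{holonomy} is its displacement vector, and its \emph{span} is the number of $P_k$ that it visits.

We rotate $S$ freely, and call vertical lines \emph{leaves}, oriented upward. A \emph{cylinder} is a maximal open annulus of parallel closed lines, and its span is theirs. We draw parts of $S$ in the plane, and call a plane region \emph{empty} if it develops into $S$ without meeting a vertex.

We use the following theorem of Galperin, Kr\"uger and Troubetzkoy \cite{GKT}: \emph{an infinite forward billiard orbit in a polygon is periodic or accumulates at a vertex.} A periodic orbit lifts to a closed line in $S$, after at most two periods. So the lines in an empty half-infinite strip are closed.

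\subsection{The involution}\label{involution}
The half-turns of the $P_k$ define an involution $\iota$ of $S$. It exchanges $A$ with $A'$ and $B$ with $B'$. Its fixed points are the \emph{centers} of the $P_k$. The quotient $\Sigma=S/\iota$ is homeomorphic to the strip $(0,1)\times\R$, with $E_k$ corresponding to $(0,1)\times\{k\}$.

We add two boundary lines to $\Sigma$, whose points are the rays issuing from $A$ and from $B$. Each line is parametrized by the counterclockwise \emph{angle} $\omega\in\R$ of the ray. A ray from $A'$ or $B'$ is given the angle of its image under $\iota$.

A saddle connection $\sigma$ is parallel to $\iota\sigma$, so the two are equal or disjoint. There are three possibilities.
\begin{itemize}
\item $\sigma=\iota\sigma$. We call $\sigma$ \emph{symmetric}. Its midpoint is a center, and it projects to a slit in $\Sigma$.
\item $\sigma$ is a gate. It projects to a simple arc joining the two boundary lines. So $\sigma\cup\iota\sigma$ separates $S$ into a \emph{lower} and an \emph{upper part}, which contain $P_{-k}$ and $P_k$ respectively for large $k$. Both are $\iota$-invariant.
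\item $\sigma$ projects to a simple arc with both ends on one boundary line. We call $\sigma$ a \emph{loop}. The arc cuts off a disc, whose preimage is the \emph{pocket} of $\sigma$. The pocket has finite area and is bounded by $\sigma\cup\iota\sigma$.
\end{itemize}
Suppose the ends of $\sigma$ have the same type, and let $\omega,\omega'$ be the angles at which $\sigma$ leaves them. Then $\omega\equiv\omega'\pmod\pi$, and $\omega=\omega'$ exactly when $\sigma$ is symmetric. If $\sigma$ is a loop, the rays from a vertex that start into its pocket are those of this type with angle between $\omega$ and $\omega'$. We call the positive integer $|\omega-\omega'|/\pi$ the \emph{size} of the loop.

\begin{lem}\label{cyl}
Every cylinder $C$ is $\iota$-invariant. The involution exchanges its two boundary components, and its middle line contains two centers.
\end{lem}
\begin{proof}
If $\iota C\neq C$, the two are disjoint and $C$ embeds in $\Sigma$. Its middle line then bounds a compact disc in the open strip, and this disc contains one half of $C$. This is impossible, since both halves accumulate at a vertex. So $\iota$ acts on $C$ as a half-turn.
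\end{proof}

\subsection{Twisting}
The next lemma is the usual simultaneous Dehn twist in parallel cylinders. Let $\gamma$ be a segment running from left to right through vertical cylinders $D_1,\dots,D_r$ in turn, and passing directly from each to the next across a saddle connection. Let $L_i$ be the circumference of $D_i$, and let $x_i>0$ be the horizontal extent of the $i$th piece of $\gamma$.

\begin{lem}\label{twist}
Let $\eta>0$ be small enough. Suppose that $u\in\R$ and $n_1,\dots,n_r\in\Z$ satisfy
\begin{equation}\label{bohr}
|n_iL_i-ux_i|<\eta\qquad(1\leq i\leq r).
\end{equation}
Then there is a segment with the same endpoints as $\gamma$, whose holonomy is that of $\gamma$ plus $(0,\sum n_iL_i)$, and which crosses the same saddle connections within $2r\eta$ of the same points. For every $\eta>0$, the set of $u$ for which \eqref{bohr} can be solved has bounded gaps.
\end{lem}
\begin{proof}
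Let $m$ be the slope of $\gamma$, and put $X_i=x_1+\dots+x_i$ and $N_i=n_1L_1+\dots+n_iL_i$. Replace the $i$th piece of $\gamma$ by the segment that winds $n_i$ more times around $D_i$. This gives a broken line which develops with corners $(X_i,mX_i+N_i)$. Since $|N_i-uX_i|<r\eta$, the chord joining its ends passes within $2r\eta$ of each corner. For small $\eta$ the chord therefore crosses the same saddle connections. The last claim is the uniform recurrence of a linear flow on a torus.
\end{proof}

\section{Setup}\label{setup}
\subsection{Centers in pockets}
\begin{lem}\label{sweep}
Let $\tau$ be a loop and $v$ one of its ends. Consider a family of rays entering the pocket, one through each point of $\tau$, which are parallel or issue from a common point of the plane. Then the pocket contains a symmetric saddle connection starting at $v$, all of whose interior points are reached by these rays without leaving the pocket or meeting a vertex.
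\end{lem}
\begin{proof}
We use induction on the size of $\tau$. Slide $\tau$ along the rays, keeping it parallel to itself. Omit the endpoint on the side of $v$ and keep the other one. This gives half-open segments $\tau_s$, $s>0$, which are at least as long as $\tau$.

If $\tau_s$ overlaps $\tau$ or $\iota\tau$, then it contains an end of that saddle connection. So $\tau_s$ stays in the pocket until it first contains a vertex. It must eventually contain one. Otherwise an infinite strip based on $\tau$ would stay in the pocket without returning to $\tau$, which finite area forbids. Let $w$ be a vertex on the first such $\tau_s$, and let $\tau'$ be the segment from $v$ to $w$. It is a saddle connection in the pocket, and the rays reach all its interior points.

Let $\omega$ and $\omega'$ be the angles of $\tau$ at $v$ and at its other end. Assume $\omega<\omega'$, the other case being the mirror image. Then $\tau'$ leaves $v$ at an angle $\omega_1\in(\omega,\omega+\pi)$. Its angle $\omega_1'$ at $w$ lies in $[\omega,\omega']$ and is congruent to $\omega_1$ modulo $\pi$. Hence $\omega_1'\geq\omega_1$.

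If $\omega_1'=\omega_1$, then $\tau'$ is symmetric and we are done. Otherwise $\tau'$ is a loop of smaller size. Its pocket lies in that of $\tau$, on the side of $\tau'$ with angles larger than $\omega_1$. So the rays crossing $\tau'$ enter this pocket, and the inductive hypothesis applies to them.
\end{proof}

\begin{lem}\label{triangle}
Let $\sigma$ be a vertical saddle connection, drawn from $(0,-\ell)$ to $(0,0)$, with no cylinder adjacent to it on the right. Suppose that $\sigma$ is a gate, or a loop whose pocket is on its right. Then there are saddle connections $\tau$ from $(0,0)$ to points $(x,y)$, with $x>0$ arbitrarily small and $y$ arbitrarily large, such that:
\begin{enumerate}
\item the triangle spanned by $\sigma$ and $\tau$ is empty, except for its corners;
\item $\tau$ is symmetric or a gate, and is symmetric if $\sigma$ is a loop.
\end{enumerate}
\end{lem}
\begin{proof}
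Let $h>0$ be small. The half-strip $(0,h)\times[-\ell,\infty)$ is not empty, since otherwise its leaves would be closed. Let $(x,y)$ be a lowest vertex in it, and let $\tau$ join $(0,0)$ to $(x,y)$. Only finitely many leaves through a short horizontal segment hit a vertex within a given time, so $y\to\infty$ as $h\to0$.

Neither $\sigma$ nor $\iota\sigma$ crosses $\tau$, for its lower end would then lie in the empty rectangle $(0,x)\times[-\ell,y)$. In particular, if $\sigma$ is a loop then $\tau$ lies in its pocket and is not a gate. So we are done unless $\tau$ is a loop.

In that case $\sigma$ lies outside the pocket of $\tau$. Indeed, either $\sigma$ is a gate, or the pocket of $\tau$ is inside that of $\sigma$. If $\sigma$ leaves $(0,0)$ at angle $\omega$, then $\tau$ leaves at an angle $\omega_1\in(\omega,\omega+\pi)$. The angle at the other end of $\tau$ cannot be at most $\omega_1-\pi$, since $\sigma$ would then start into the pocket. So it exceeds $\omega_1$, and the pocket lies above $\tau$.

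Apply Lemma \ref{sweep} to the upward vertical rays through $\tau$. We get a symmetric saddle connection from $(0,0)$ to a point $(x^*,y^*)$ with $0<x^*\leq x$. The region below it, down to height $-\ell$, is empty, and $y^*\geq y$ by the choice of $(x,y)$. This saddle connection has the required properties.
\end{proof}

\subsection{Segments of large span}
\begin{lem}\label{gates}
At each vertex, the angles of gates are dense in $\R$.
\end{lem}
\begin{proof}
By symmetry we need only consider $A$. Let $G$ be the set of angles of gates at $A$. It is nonempty, and $G+2\beta=G$ because of $\rho$. We show that $\omega\in G$ implies $\omega+\pi\in\overline G$. This suffices, since the numbers $n\pi+2j\beta$ with $n\geq0$ and $j\in\Z$ are dense.

Draw the gate $\sigma$ of angle $\omega$ from $(0,0)$ down to $(0,-\ell)$. We need gates from $(0,0)$ into the right half-plane that point almost straight up.

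If a cylinder is adjacent to $\sigma$ on the right, then by Lemma \ref{cyl} its other boundary contains $\iota\sigma$, and hence a vertex of type $B$. Join $(0,0)$ to higher and higher lifts of this vertex.

Otherwise take $\tau$ from Lemma \ref{triangle}. If $\tau$ is a gate, we are done. If $\tau$ is symmetric, the side of the triangle from $(x,y)$ to $(0,-\ell)$ is a gate. The involution acts as the half-turn about the midpoint of $\tau$, and takes this side to a gate from $(0,0)$ to $(x,y+\ell)$.
\end{proof}

\begin{prop}\label{dense}
For every nonempty open set $U$ there is $K$ such that every segment of span at least $K$ meets $U$.
\end{prop}
\begin{proof}
Every point of $S$ is within a bounded distance of a vertex, so no infinite sector is empty. Following a fan of vectors of $U$ backward, we find a ray from a vertex that meets $U$. Nearby rays from this vertex also meet $U$. By Lemma \ref{gates}, some gate $\sigma$ meets $U$. Let $\psi_0$ be its direction.

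A line which crosses $\sigma$ in a direction close to $\psi_0$ runs alongside $\sigma$ and meets $U$. It does so inside a fixed finite union $\bigcup_{|k|<k_0}P_k$, which we may take to contain $\sigma$.

A given direction crosses $\sigma$ from the lower part to the upper part exactly when it crosses $\iota\sigma$ from the upper part to the lower part. So on one side of $\psi_0$ there is an interval $I^+$ of directions in which a line can pass from the lower part to the upper part only through $\sigma$. On the other side there is an interval $I^-$ with the same property for passing from upper to lower. Take both intervals close to $\psi_0$. Then a segment from $P_{-k_0}$ to $P_{k_0}$ with direction in $I^+$ meets $U$. So does a segment from $P_{k_0}$ to $P_{-k_0}$ with direction in $I^-$.

Rotation by $2\beta$ is minimal. Hence there is $N$ such that, for every direction $\psi$, any $N$ consecutive terms of the sequence $\psi-2j\beta$ meet both $I^+$ and $I^-$. So if $K$ is large and a segment has span at least $K$, its image under some $\rho^{-j}$ contains a segment of one of the two kinds above. Since $U$ is $\rho$-invariant, the proposition follows.
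\end{proof}

\subsection{A chain of cylinders}
From now until the end of Section \ref{mixing}, we assume that the vertical direction is perpendicular and that no gate is vertical. After relabelling, the vertical is orthogonal to $e_0$, or $a=b$ and it is orthogonal to the diagonal $AA'$ of $P_0$.

In both cases $S$ has a reflection with horizontal axis. The axis is $E_0$ in the first case and the diagonal in the second. A leaf which crosses the axis twice is symmetric about both crossings, so it is closed. In the second case, each passage of a leaf through $P_0$ crosses the diagonal and has exactly one end on $E_0$. So in both cases \emph{a leaf which crosses $E_0$ twice is closed}.

\begin{prop}\label{chain}
There are vertical cylinders $C_1,C_2,\dots$, with spans tending to infinity, and a segment $J$ which crosses them in turn from left to right, passing directly from each to the next.
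\end{prop}
\begin{proof}
Let $E$ be the side in $E_0$ through which leaves enter $P_0$. Fix $K\geq1$, and follow each leaf from $E$ until it next meets $E_0\cup E_K$. Finitely many of these leaves hit a vertex first, and they cut $E$ into open intervals. The area between $E_0$ and $E_K$ is finite, so some leaf from each interval reaches $E_0\cup E_K$. The other leaves from that interval run parallel to it. An interval whose leaves return to $E_0$ is a full cross-section of a cylinder. Let $I_K$ be the union of the intervals whose leaves reach $E_K$.

\emph{$I_K$ consists of at most one interval.} Take two points of $I_K$. Their leaves project to disjoint simple arcs crossing the part of $\Sigma$ between $E_0$ and $E_K$. These arcs cut out a compact disc in the open strip. A leaf starting between the two points stays in this disc until it meets $E_0\cup E_K$, so it hits no vertex. Thus the two points lie in the same interval.

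\emph{$I_K$ is nonempty.} Otherwise the closures of finitely many cylinders cover $E$. By Lemma \ref{cyl} they cover $E_0$. Their boundaries consist of finitely many vertical saddle connections, none of which is a gate. Finitely many disjoint loops and slits do not separate the two ends of $\Sigma$. So for every $N$ there is a path from $P_{-N}$ to $P_N$ avoiding these boundaries. It crosses $E_0$, so it lies in one of the cylinders. This is impossible for large $N$.

\emph{The length of $I_K$ tends to $0$.} The intervals $I_K$ are nested. The horizontal width of $I_K$ is at most that of $E_K$, because distinct leaves are disjoint. Since $\beta$ is irrational, the sides in $E_K$ are arbitrarily close to vertical for suitable large $K$.

So the closures of the $I_K$ shrink to a point $p$, and one component $J$ of $E\setminus\{p\}$ meets every $I_K$. The set $J\setminus I_K$ is made of finitely many cross-sections of cylinders and their endpoints. Hence $J$ is cut into a sequence of consecutive cross-sections converging to $p$. Those contained in $I_K$ belong to cylinders of span at least $K$. Orient $J$ toward $p$, and replace it by $\iota J$ if it runs from right to left.
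\end{proof}

\section{Proof of Theorem \ref{criterion}}\label{mixing}
\subsection{Visit times modulo a period}
We first show that the periods of long closed orbits do not lie in an arithmetic progression.

\begin{lem}\label{periods}
For all $d>0$ and $K$, there is a closed line of span at least $K$ whose length is not in $d\Z$.
\end{lem}
\begin{proof}
A segment joining two centers is symmetric about both of its ends. So it lies on a closed line, and twice its length is a multiple of the length of that line. We will find three such segments, of span at least $K$, with holonomies $v-w$, $v$ and $v+w$ satisfying
\begin{equation}\label{defect}
0<|v+w|+|v-w|-2|v|<d/2.
\end{equation}
Their lengths cannot all lie in $\frac d2\Z$, which proves the lemma.

Choose distinct consecutive cylinders $C_m,C_{m+1}$ of span at least $K$. Let $\sigma$ be the saddle connection on which $J$ passes between them. It is vertical, so it is not a gate. By Lemma \ref{cyl} it is not symmetric. So it is a loop. Applying $\iota$ if necessary, assume that its pocket is on its right, and let $C$ be the cylinder on its left.

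A center $q$ of $C$ sees all of $\sigma$ across $C$. By Lemma \ref{sweep}, some segment $\gamma$ from $q$ crosses $\sigma$, stays in the pocket and ends at a center. The pocket contains only finitely many vertical cylinders, so there are two cases.

\emph{Case 1: $\gamma$ crosses only vertical cylinders.} Take $\eta$ from Lemma \ref{twist}, and let $\mathcal B$ be the set of $u$ for which \eqref{bohr} can be solved with $\eta/2$ in place of $\eta$. Fix a large $u_1\in\mathcal B$, with integers $n_i'$, and put $w=(0,\sum n_i'L_i)\neq0$. For $u\in\mathcal B$, with integers $n_i$, apply Lemma \ref{twist} to $u-u_1$, $u$ and $u+u_1$, with the integers $n_i-n_i'$, $n_i$ and $n_i+n_i'$. This gives three segments between centers, with holonomies $v-w$, $v$ and $v+w$.

Let $u\to\infty$. The horizontal component of $v$ is positive and bounded, and its vertical component tends to infinity. So the middle expression in \eqref{defect} is positive and tends to $0$. Each segment winds around $C$ many times, so its span is at least $K$.

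\emph{Case 2: $\gamma$ reaches a vertical saddle connection $\sigma'$ with no cylinder on its right.} Let $p$ be the first point where this happens. There is a cylinder on the left of $\sigma'$, so by Lemma \ref{cyl} it is not symmetric. Hence it is a loop. Before reaching $p$, the segment $\gamma$ has crossed neither $\sigma'$ nor $\iota\sigma'$, since otherwise $\sigma'$ would have cylinders on both sides. Also $q$ lies outside the pocket of $\sigma'$. So this pocket is on the right of $\sigma'$.

Apply Lemma \ref{triangle} to $\sigma'$, and let $c$ be the midpoint of the resulting symmetric saddle connection. It is a center which is visible from every point of $\sigma'$. Its horizontal distance $\epsilon$ from $\sigma'$ can be made arbitrarily small, and the slope of the segment $pc$ tends to infinity as $\epsilon\to0$.

Apply the construction of Case 1 to the part of $\gamma$ from $q$ to $p$. Since $\mathcal B$ has bounded gaps, we can choose $u\in\mathcal B$ within a bounded distance of the slope of $pc$. The three twisted segments from $q$ to $p$ then have slopes within a bounded distance of that slope. Extend each of them by $pc$. The chord of the resulting broken line stays within vertical distance $O(\epsilon)$ of it. For small $\epsilon$ the chord therefore crosses the same saddle connections, and is a segment from $q$ to $c$.

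These three segments again have holonomies of the form $v-w$, $v$ and $v+w$. Letting $\epsilon\to0$, we conclude as in Case 1.
\end{proof}

\begin{prop}\label{phases}
Let $V$ be a nonempty open set and let $L,\delta>0$. There are a nonempty open set $W$ and $T>0$ with the following property. Every trajectory starting in $W$ is defined up to time $T$, and the times in $[0,T]$ at which it is in $V$ are $\delta$-dense modulo $L$.
\end{prop}
\begin{proof}
We use a topological form of the group of essential values of a cocycle. Let $H$ be the set of $g\in\R/L\Z$ such that every nonempty open set $O$ has return times arbitrarily close to $g$ modulo $L$. Here a return time is the length of a trajectory from $O$ to $O$.

Clearly $H$ is closed. It is also closed under addition. Indeed, if $t$ is a return time of $O$, then the points of $O$ which are in $O$ at time $t$ form a nonempty open set $O'$. If $t'$ is a return time of $O'$, then $t'+t$ is a return time of $O$. So either $H=\R/L\Z$, or $H\subset d\Z/L\Z$ for some $d>0$ with $L\in d\Z$.

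Suppose the latter. Every $g\notin H$ has a neighborhood which contains no return time of some nonempty open set $O_g$. Finitely many of these neighborhoods cover the compact set $\{g:\operatorname{dist}(g,d\Z)\geq d/4\}$. By Proposition \ref{dense}, every closed line of sufficiently large span meets each of the corresponding sets $O_g$. So all positive multiples of its length are within $d/4$ of $d\Z$. This forces the length to lie in $d\Z$, contradicting Lemma \ref{periods}.

Thus $H=\R/L\Z$. Put $O_0=V$. Inductively choose a nonempty open set $O_{n}\subset O_{n-1}$ which flows into $O_{n-1}$ in a time $t_n\in(\delta/2,\delta)+L\Z$. A trajectory starting in $O_N$ is in $V$ at the times $0$, $t_N$, $t_N+t_{N-1}$, and so on. Take $N>2L/\delta$, $W=O_N$ and $T=t_1+\dots+t_N$.
\end{proof}

\subsection{Completion of the argument}
\begin{proof}[Proof of Theorem \ref{criterion}]
Let $U$ and $V$ be nonempty open sets. By Propositions \ref{dense} and \ref{chain}, some $C_i$ contains a point $p$ whose upward vector is in $U$. Let $L$ be the circumference of $C_i$. Choose $\kappa>0$ so that $C_i$ contains the square of side $2\kappa$ centered at $p$, and all vectors based in this square and close enough to the upward direction are in $U$.

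Take $W$ and $T$ from Proposition \ref{phases}, for $V$, $L$ and $\delta=\kappa/2$. For some $j>i$, the cylinder $C_j$ contains a point $p'$ whose upward vector is in $W$. Let $X>0$ be the horizontal distance from $p$ to $p'$, measured across $C_i,\dots,C_j$.

Apply Lemma \ref{twist} to the part of $J$ that crosses $C_i,\dots,C_j$. For $u$ in a set with bounded gaps, we obtain a segment $\gamma_u$ of slope $u+O(1)$ which crosses these cylinders completely. Here and below the implied constants do not depend on $u$, and $u$ is large and positive. Parametrize $\gamma_u$ by arc length. It passes within $O(1/u)$ of $p$ at some time $s_0$, and within $O(1/u)$ of $p'$ at some time $s_1$. We have
\[
s_1-s_0=Xu+O(1).
\]

Suppose $|s-s_0|\leq\kappa u/2$. Between times $s_0$ and $s$, the segment moves horizontally by at most $\kappa/2+O(1/u)$, and vertically by $s-s_0+O(1/u)$. Hence
\begin{equation}\label{inU}
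\gamma_u\text{ is in $U$ at time $s$ if }\quad|s-s_0|\leq\frac{\kappa u}2\quad\text{and}\quad\operatorname{dist}(s-s_0,L\Z)\leq\frac\kappa2 .
\end{equation}
At time $s_1$ it is in $W$, so it continues without meeting a vertex until time $s_1+T$.

Now let $t$ satisfy $|t-Xu|\leq\kappa u/4$. By the choice of $W$, there is $s_2\in[s_1,s_1+T]$ at which the trajectory is in $V$, with
\[
\operatorname{dist}(s_2-t-s_0,L\Z)\leq\kappa/2 .
\]
Moreover $|s_2-t-s_0|\leq\kappa u/4+O(1)\leq\kappa u/2$. By \eqref{inU}, the trajectory is in $U$ at time $s_2-t$. So there is a trajectory of length $t$ from $U$ to $V$.

The admissible values of $u$ have bounded gaps. So the intervals $|t-Xu|\leq\kappa u/4$ cover all sufficiently large $t$.
\end{proof}

\section{Proof of Theorems \ref{right} and \ref{para}}\label{arith}
\begin{lem}\label{sum}
The holonomy of a gate can be written as a finite sum $\sum n_ke_k$ with $n_k\in\Z$ and $\sum n_k=\pm1$.
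\end{lem}
\begin{proof}
Put $\chi(A)=-1$, $\chi(A')=1$ and $\chi(B)=\chi(B')=0$. A side leaving $A$ has holonomy $e_k$ for some $k$, and a side leaving $A'$ has holonomy $-e_k$. So along any oriented side with holonomy $\pm e_k$, the function $\chi$ changes by $\pm1$, with the same sign. Push the gate across the parallelograms to a path made of sides. This expresses its holonomy as $\sum n_ke_k$, where $\sum n_k$ is the total change in $\chi$. That change is $\pm1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{para}]
By Theorem \ref{criterion}, it suffices to find a perpendicular direction with no gate.

In case (1), take the direction orthogonal to $e_0$. By Lemma \ref{sum}, a gate in this direction gives
\[
\sum_{k\text{ even}}n_k\cos k\beta+\frac ba\sum_{k\text{ odd}}n_k\cos k\beta=0,\qquad\sum n_k=\pm1 .
\]
The left side of the first equation is a polynomial in $\cos\beta$ over $\Q(b/a)$, so this polynomial vanishes identically. The two sums give its even and odd parts, so each of them vanishes identically. Evaluating them at $\cos\beta=1$ gives $\sum n_k=0$, a contradiction.

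In case (2), put $\alpha=\beta/2$. Replacing $\beta$ by $\pi-\beta$ if necessary, assume that $1/(2\sin\alpha)$ is not an algebraic integer. Take the direction orthogonal to the diagonal $AA'$ of $P_0$. The component of $e_k$ along this diagonal is $af_k\cos\alpha$, where $f_k=\cos((2k-1)\alpha)/\cos\alpha$. With $s=4\sin^2\alpha$ we have
\[
f_0=f_1=1,\qquad f_{k+1}+f_{k-1}=(2-s)f_k .
\]
So each $f_k$ is an integer polynomial in $s$ with constant term $1$. A gate in our direction gives $\sum n_kf_k=0$, which is an integer polynomial equation for $s$ with constant term $\pm1$. Then $1/s$ is an algebraic integer, and so is its square root $1/(2\sin\alpha)$. This is a contradiction.

Finally, folding a rhombus along one or both diagonals takes billiard trajectories to billiard trajectories of the same length in an isosceles or a right triangle. The trajectories of length $t$ between two open sets form an open set, so we may choose one that misses the center of the rhombus. Hence topological mixing passes to these triangles.
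\end{proof}

\begin{proof}[Proof of Theorem \ref{right}]
If $\alpha$ is an acute angle of the triangle, then $c/2a$ and $c/2b$ are $1/(2\sin\alpha)$ and $1/(2\cos\alpha)$ in some order. Apply case (2) of Theorem \ref{para} to the rhombus with angle $2\alpha$, and fold along both diagonals.
\end{proof}

\begin{proof}[Proof of Corollary \ref{masses}]
Let $m=(b/a)^2$ be the mass ratio. Then $(c/2a)^2=(1+m)/4$ and $(c/2b)^2=(1+m^{-1})/4$. If both are algebraic integers, then $m$ is an algebraic unit. So $m$ is not transcendental, and if it is rational then it equals $1$.

It remains to check that the angles are irrational. For an acute angle $\alpha$ we have $\cos2\alpha=\pm(1-m)/(1+m)$. If $\alpha$ is rational, then $2\cos2\alpha$ is an algebraic integer, so $m$ is algebraic. If $m$ is also rational, then $2\cos2\alpha\in\{0,\pm1\}$, so $m\in\{1,3,1/3\}$. None of these is the squared ratio of two unequal integers.
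\end{proof}

\section{Concluding remarks}
\begin{rem}
Theorem \ref{right} does not cover every irrational right triangle. It leaves out those for which $m=(b/a)^2$ is an algebraic unit congruent to $-1$ modulo $4$, such as $m=(7+4\sqrt3)^3$. Theorem \ref{criterion} still applies to such a triangle unless every perpendicular direction contains a gate. If each does, the chain of cylinders stops, and beyond it there may be a compact minimal component. We do not know how to control the time that a trajectory needs to cross such a component. We expect these triangles to be topologically mixing as well.
\end{rem}

\begin{rem}
The trajectories we construct are almost parallel to one fixed direction, and they form a set whose measure tends to zero with time. So the proof says nothing about mixing with respect to Liouville measure. It also depends on the involution $\iota$, which a general triangle does not have.
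\end{rem}

\end{document}
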